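\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bit}{\{0,1\}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\distCond}[3]{\Delta\left(#1\,;\,#2 \,\middle|\, #3\right)}
\newcommand{\Ext}{\mathtt{Ext}}
\newcommand{\snm}{\mathtt{snm}}
\newcommand{\Samp}{\mathtt{Samp}}
\newcommand{\Dig}{\mathtt{Dig}}
\newcommand{\Sel}{\mathbf{Sel}}
\newcommand{\innerE}{\mathbf{E}}
\newcommand{\nmExt}{\mathbf{2NMExt}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
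\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\title{Non-Malleable Two-Source Extractors with Negligible Error\\ for Subpolynomial Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A two-source non-malleable extractor turns two independent weak $n$-bit sources into a string that looks uniform even to someone who sees the output on tampered copies of the sources. Cryptographic applications need its error to be negligible.

Aggarwal, Chung and Obremski achieved this when one source has polylogarithmic min-entropy and the other has entropy rate above $4/5$, and Li lowered the rate to $2/3$. Very recently, Li handled two sources of min-entropy $Cn/\log n$. Without non-malleability, Doron and Goodman reached min-entropy $n^{1-c}$ for some constant $c>0$.

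We construct a strong two-source non-malleable extractor for all min-entropies $k_1\le k_2$ with $\log k_1\cdot\log k_2\ge C\log n\log\log n$. It outputs $\Omega(k_1)$ bits with error $2^{-k_1^{\Omega(1)}}$. In particular, for every constant $\delta>0$, one source may have polylogarithmic min-entropy and the other $n^{\delta}$. Alternatively, both may have min-entropy $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$. To our knowledge, neither case was known with negligible error even for ordinary two-source extractors. Our main tool is a two-source condenser that can be approximated by short sums of one-way communication protocols.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Two-source extractors.}
A random function extracts from two independent $n$-bit sources of min-entropy $O(\log(n/\eps))$ with error $\eps$. Explicit constructions with negligible error are much weaker. Chor and Goldreich~\cite{CG88} handled entropy rate above $1/2$, and Bourgain~\cite{Bou05} went slightly below $1/2$. Raz~\cite{Raz05} allowed one source to have logarithmic min-entropy, provided that the other has rate above $1/2$. Chattopadhyay and Zuckerman~\cite{CZ19} reached polylogarithmic min-entropy in both sources, but their error is only polynomially small.

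\paragraph{Non-malleable two-source extractors.}
Following the seeded notion of Dodis and Wichs~\cite{DW09}, Cheraghchi and Guruswami~\cite{CG17} asked for a two-source extractor with
\[
\nmExt(X,Y),\ \nmExt(f(X),g(Y))\ \approx_\eps\ U_m,\ \nmExt(f(X),g(Y))
\]
whenever at least one of $f,g$ has no fixed point. Such extractors are used for non-malleable codes, and for privacy amplification when the adversary can tamper with memory. The first constructions~\cite{CGL16,Li17} needed entropy rate close to $1$ in both sources. Aggarwal, Chung and Obremski~\cite{ACO23} showed that polylogarithmic min-entropy in one source and rate $4/5+\gamma$ in the other suffice. Li~\cite{Li23} improved this to logarithmic min-entropy and rate $2/3+\gamma$, with exponentially small error. Li and Zhong~\cite{LZ24} handled two sources of polylogarithmic min-entropy, with polynomially small error.

\paragraph{State-of-the-art constructions.}
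Two recent papers went well below these rates with negligible error. Li~\cite{Li26} gives non-malleable extractors for two sources of any constant entropy rate with error $2^{-\Omega(n)}$, and for min-entropy $Cn/\log n$ with error close to $2^{-\sqrt n}$. Doron and Goodman~\cite{DG26} give an ordinary two-source extractor for min-entropy $n^{1-c}$ with error $2^{-n^{\Omega(1)}}$, where $c>0$ is a universal constant. Both use approximate duality for low-rank matrices, and both need high entropy in each of the two sources. See Table~\ref{table:main}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
Citation & Left entropy $k_1$ & Right entropy $k_2$ & Error\\\hline
\multicolumn{4}{|l|}{\textbf{Two-source}}\\\hline
\cite{Raz05} & $O(\log n)$ & $(1/2+\gamma)n$ & $2^{-\Omega(k_1)}$\\
\cite{CZ19} & $\polylog(n)$ & $\polylog(n)$ & $n^{-\Omega(1)}$\\
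\cite{DG26} & $n^{1-c}$ & $n^{1-c}$ & $2^{-n^{\Omega(1)}}$\\\hline
\multicolumn{4}{|l|}{\textbf{Two-source, non-malleable}}\\\hline
\cite{ACO23} & $\polylog(n)$ & $(4/5+\gamma)n$ & $2^{-k_1^{\Omega(1)}}$\\
\cite{Li23} & $O(\log n)$ & $(2/3+\gamma)n$ & $2^{-\Omega(k_1)}$\\
\cite{LZ24} & $\polylog(n)$ & $\polylog(n)$ & $n^{-\Omega(1)}$\\
\cite{Li26} & $\delta n$ & $\delta n$ & $2^{-\Omega(n)}$\\
\cite{Li26} & $Cn/\log n$ & $Cn/\log n$ & $2^{-n^{1/2-\gamma}}$\\\hline
This work & $(\log n)^{C/\delta}$ & $n^{\delta}$ & $2^{-k_1^{\Omega(1)}}$\\
This work & $2^{C\sqrt{\log n\log\log n}}$ & $2^{C\sqrt{\log n\log\log n}}$ & $2^{-k_1^{\Omega(1)}}$\\\hline
\end{tabular}
\caption{Explicit extractors for two $n$-bit sources. The constants $\gamma,\delta>0$ are arbitrarily small, while $c$ and $C$ are particular constants that vary between rows.}
\label{table:main}
\end{table}

The natural goal of this line of work is the following.

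\begin{question}\label{q:main}
Is there an explicit two-source non-malleable extractor with negligible error when both sources have polylogarithmic min-entropy?
\end{question}

\paragraph{Our Contributions and Roadmap of the Paper.}
Our main result (Theorem~\ref{thm:main}) is an explicit strong two-source non-malleable extractor for all min-entropies $k_1\le k_2\le n$ such that
\[
\log k_1\cdot\log k_2\ \ge\ C\log n\log\log n .
\]
It outputs $ck_1$ bits with error $2^{-k_1^c}$, where $C,c>0$ are absolute constants. The last two rows of Table~\ref{table:main} are special cases. The first of them replaces the requirement $(4/5+\gamma)n$ in the main theorem of~\cite{ACO23} by $n^\delta$, with the same kind of error and output length. The second replaces $Cn/\log n$ in~\cite{Li26}, and $n^{1-c}$ in~\cite{DG26}, by $n^{o(1)}$.

We do not settle Question~\ref{q:main}: our two entropies cannot both be polylogarithmic. Also, within their entropy ranges, the extractors of~\cite{Li23,Li26} have smaller error than ours, and those of~\cite{Li26,DG26} have longer output. The paper is organized as follows.
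\begin{itemize}
\item Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelims} states the known results that we use.
\item Section~\ref{sec:generic} defines \emph{tame} condensers. It shows that a tame condenser turns a non-malleable extractor for high entropy into one for low entropy.
\item Section~\ref{sec:condenser} constructs a tame condenser. This is the main technical step.
\item Section~\ref{sec:final} proves the main theorem. For $k_1=k_2$ it also handles any constant number of tamperings.
\item Section~\ref{sec:long} increases the output length to almost $k_2/2$.
\end{itemize}

\section{Technical Overview}\label{sec:overview}

\subsection{Tame Condensers and Our Compiler}

With a short uniform seed $\sigma$, the problem would be easy. We could apply seeded extractors to $X$ and $Y$, and feed the results to a non-malleable extractor for high entropy. As in~\cite{ACO23}, we would append short hashes so that tampered inputs do not collide with the original ones. Call the resulting function $H_\sigma(X,Y)$.

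We have no seed, so we compute one, $\sigma=\Sel(X,Y)$, and output $H_\sigma(X,Y)$. A seed of high entropy rate is enough, and low-error two-source condensers for polylogarithmic min-entropy are known from Ben-Aroya, Cohen, Doron and Ta-Shma~\cite{BCDT19}. The difficulty is that the event $\Sel(X,Y)=\sigma$ may be correlated with $H_\sigma(X,Y)$.

After we discard a small part of each source, $H_\sigma$ has error $2^{-\Omega(k_1)}$, which is far below $2^{-|\sigma|}$. It keeps this error on every large rectangle. It is therefore uncorrelated with any protocol in which the holder of $Y$ sends much fewer than $k_2$ bits to the holder of $X$, and with any sum of $2^{o(k_1)}$ such protocols. We call $\Sel$ \emph{tame} if the indicator of $\Sel=\sigma$ is close in $L_1$ to such a sum. For a tame condenser, the correlation above is negligible. This step is an instance of the generalized discrepancy method (see~\cite{She11}). The seed computed from the tampered sources is tame too, which gives non-malleability.

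\subsection{Constructing a Tame Condenser}

We start from the reduction of Chattopadhyay and Zuckerman~\cite{CZ19}. It derives $\poly(n)$ seeds from $y$ and applies a seeded non-malleable extractor to $X$ with each of them. Most of the resulting bits are good, meaning that they are almost independent in small groups. The bits are then fed to a shallow circuit that the few bad bits are unlikely to influence.

The good bits are no obstacle to tameness. By Braverman's theorem~\cite{Bra10}, a shallow circuit in them is close to a low-degree polynomial, and a monomial can be evaluated once a few seeds have been sent. The bad bits are the obstacle. There can be $n/\polylog(n)$ of them, they can all enter one gate, and that gate matters with probability $1/\poly(n)$. Sending all their seeds would reveal $y$.

We avoid this by deriving the seeds along a tree of NOR gates. Every second level of the tree carries \emph{digests} of $y$. The root carries $y$, and each digest is computed from the one above it and is shorter by a factor $B$. So there are $L\approx\log n/\log B$ levels of digests. We call a digest bad if more than about $B$ of the digests directly below it are bad. Two facts then give tameness.
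\begin{enumerate}
\item The digests are symbols of a list-recoverable code. Hence the set of bad digests at each level is tiny, and a bad digest has a short description however long it is. This description, together with $x$, determines the value of the \emph{whole} subtree below it. Outside such subtrees, a gate has only about $B$ bad inputs, so their joint effect costs about $B$ bits of communication.
\item Except with exponentially small probability, the good bits leave only a few of these gates able to affect the output. Which gates these are is decided by a shallow circuit in the good bits.
\end{enumerate}
The first fact requires $k_2$ to be somewhat larger than $B$. The circuits have depth $O(L)$, so the approximating polynomials have degree $(\log n)^{O(L)}$, and $k_1$ must exceed this. These two requirements give our condition on $\log k_1\cdot\log k_2$. They also explain why the method stops short of Question~\ref{q:main}.

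Two layers of NOR gates resist bad inputs in the manner of the functions of Ajtai and Linial~\cite{AL93}. At the leaves we use the two-step sampling of Ben-Aroya, Doron and Ta-Shma~\cite{BDT17}. Trees of shorter and shorter pieces of a source appear, with a different analysis, in the disperser of Barak, Rao, Shaltiel and Wigderson~\cite{BRSW12}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Random Variables and Entropy}

Logarithms are to base $2$, and $\circ$ denotes concatenation. We write $U_m$ for an independent uniform $m$-bit string, and $\distCond{A}{A'}{Z}$ for the statistical distance between $(A,Z)$ and $(A',Z)$. The min-entropy of $X$ is $H_\infty(X)=-\log\max_x\Pr[X=x]$. An \emph{$(n,k)$-source} is a random variable on $\bit^n$ with min-entropy at least $k$. Conditioning on an event of probability $\pi$ lowers min-entropy by at most $\log(1/\pi)$. The \emph{bias} of a random bit $Z$ is $|\bE(-1)^Z|$. \emph{Explicit} means computable in deterministic polynomial time. Explicit finite fields of characteristic two, and irreducible polynomials over them, are provided by~\cite{Sho90}.

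\subsection{Extractors}

\begin{definition}[Seeded extractor]
A function $\Ext:\bit^n\times\bit^d\to\bit^m$ is a \emph{strong seeded $(k,\eps)$-extractor} if $\distCond{\Ext(X,S)}{U_m}{S}\le\eps$ for every $(n,k)$-source $X$ and an independent uniform seed $S$.
\end{definition}

Such an extractor is a sampler~\cite{Zuc97}. For every $\cA\subseteq\bit^m$, fewer than $2^k$ strings $z$ satisfy
\begin{equation}\label{eq:sampler}
\Pr_S[\Ext(z,S)\in\cA]>|\cA|2^{-m}+\eps ,
\end{equation}
since otherwise the uniform distribution on these strings would contradict the definition.

\begin{definition}[Two-source non-malleable extractor]
A function $E:\bit^n\times\bit^n\to\bit^m$ is a \emph{$t$-non-malleable $(k_1,k_2,\eps)$-extractor} if the following holds. Let $X$ be an $(n,k_1)$-source and $Y$ an independent $(n,k_2)$-source. For $i\in[t]$ let $f_i,g_i:\bit^n\to\bit^n$ be functions, at least one of which has no fixed point. Put $Z'=(E(f_i(X),g_i(Y)))_{i\in[t]}$. Then
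\[
\distCond{E(X,Y)}{U_m}{Z'}\le\eps .
\]
The extractor is \emph{strong} if this also holds with $(Z',X)$, and with $(Z',Y)$, in place of $Z'$. We omit $t$ when $t=1$.
\end{definition}

Sources of different lengths can be padded to a common length. Truncating the output preserves the definition. We use the following constructions.

\begin{lemma}[\cite{GUV09}]\label{lma:guv}
For every $\alpha\in(0,1)$ there is $C_\alpha\ge1$ such that the following holds. If $C_\alpha\le k\le n$, $2^{-\sqrt k}\le\eps\le1/2$, $m\le(1-\alpha)k$ and $d\ge C_\alpha\log(n/\eps)$, then there is an explicit strong seeded $(k,\eps)$-extractor $\bit^n\times\bit^d\to\bit^m$.
\end{lemma}

\begin{lemma}[\cite{CGL16}]\label{lma:cgl}
There is a constant $C$ such that, whenever $T\ge1$, $0<\eps\le1/2$ and $k=(T\log(n/\eps))^C\le n-1$, there is an explicit $\snm:\bit^n\times\bit^d\to\bit$ with $d\le k$ and the following property. For every $(n,k)$-source $X$, an independent uniform seed $S$, and all fixed-point-free functions $A_1,\dots,A_T:\bit^d\to\bit^d$,
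\[
\distCond{\snm(X,S)}{U_1}{S,\snm(X,A_1(S)),\dots,\snm(X,A_T(S))}\le\eps .
\]
\end{lemma}

Necessarily $d\ge\log(1/\eps)-1$ here, because some $(n,n-1)$-source makes the output constant on a given seed.

\begin{lemma}[\cite{Li23}, with rate $3/4$]\label{lma:li23}
There are constants $C_0$ and $0<c_0\le1/100$ such that for $C_0\log n\le k\le n$ there is an explicit non-malleable $(k,3n/4,2^{-c_0k})$-extractor on $n$-bit sources with output length $\lfloor c_0k\rfloor$.
\end{lemma}

The next lemma is needed only for more than one tampering.

\begin{lemma}[Special case of Theorem 1.3 of \cite{Li26}]\label{lma:li26}
For every $t\ge1$ there is $0<c_t\le1/100$ such that for all large $n$ there is an explicit strong $t$-non-malleable $(n/2,n/2,2^{-c_tn})$-extractor on $n$-bit sources with output length $\lfloor c_tn\rfloor$.
\end{lemma}

Strongness can be obtained by a standard argument (see~\cite{Li17}).

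\begin{lemma}\label{lma:strong}
A non-malleable $(k_1,k_2,\eps)$-extractor $E$ with output length $m$ is a strong non-malleable $(k_1+\log(1/\eps),\,k_2+\log(1/\eps),\,2^{2m+1}\eps)$-extractor.
\end{lemma}
\begin{proof}
Fix $X,f,g$ and let
\[
e_y(z,z')=\Pr[E(X,y)=z,\ E(f(X),g(y))=z']-2^{-m}\Pr[E(f(X),g(y))=z'].
\]
For each $(z,z')$, fewer than $2^{k_2}$ strings $y$ have $e_y(z,z')>\eps$, as otherwise the uniform distribution on them would contradict non-malleability. So a source $Y$ of min-entropy $k_2+\log(1/\eps)$ avoids all these strings except with probability $2^{2m}\eps$. For every other $y$, the statistical distance given $Y=y$ is the sum of the positive values of $e_y$, which is at most $2^{2m}\eps$. The argument for $X$ is symmetric.
\end{proof}

\subsection{Polynomial Approximation of Circuits}

Circuits have NOT gates and unbounded fan-in AND and OR gates. We write real polynomials on the Boolean cube in the basis $\chi_S(\xi)=(-1)^{\sum_{i\in S}\xi_i}$. The next lemma is Harsha and Srinivasan's strengthening~\cite{HS19} of the theorems of Braverman~\cite{Bra10} and Tal~\cite{Tal17} that bounded independence fools shallow circuits. We state it in the equivalent form given by Bazzi's duality~\cite{Baz09}.

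\begin{lemma}[\cite{HS19,Baz09}]\label{lma:sandwich}
Let $F$ be computed by a circuit of size $N\ge4$ and depth $h$, and let $0<\zeta\le1/2$. There are polynomials $P^-\le F\le P^+$ of degree at most $(\log N)^{O(h)}\log(1/\zeta)$ such that, under the uniform distribution, $\bE[F-P^-]\le\zeta$ and $\bE[P^+-F]\le\zeta$.
\end{lemma}

Every coefficient of $P^\pm$ has absolute value at most $\bE|P^\pm|\le2$.

\section{A Generic Construction from a Tame Condenser}\label{sec:generic}

\begin{definition}[Simple function]
A real function on $\bit^n\times\bit^n$ is \emph{$K$-simple} if it has the form $\psi(y)\,\phi(x,\mu(y))$, where $|\psi|,|\phi|\le1$ and the \emph{message} $\mu(y)$ takes at most $2^K$ values.
\end{definition}

The product of a $K$-simple and a $K'$-simple function is $(K+K')$-simple. Substituting $f(x)$ for $x$ and $g(y)$ for $y$ preserves simplicity.

\begin{definition}[Tame condenser]\label{def:tame}
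Let $\Sel:\bit^n\times\bit^n\to\bit^s$. It is a \emph{$(\kappa,\Gamma)$-condenser} if $H_\infty(\Sel(X,Y))\ge s-\Gamma$ for all independent $(n,\kappa)$-sources $X,Y$.

It is \emph{$(Q,u,\kappa,K)$-tame} if for every random variable $X$ on $\bit^n$, every $\sigma\in\bit^s$ and every integer $\ell\in[s,u]$, there is a function $P(x,y)$ such that:
\begin{enumerate}
\item $\bE_X\big|\ind{\Sel(X,y)=\sigma}-P(X,y)\big|\le2^{-\ell}$ for every $y$;
\item $|P|\le2^{Q\ell}$ everywhere;
\item $P$ is a sum of at most $2^\kappa$ functions that are $K$-simple.
\end{enumerate}
\end{definition}

Tameness makes no assumption on entropy, because it will also be applied to tampered sources. The function $P$ appears only in the analysis and need not be efficiently computable.

\begin{theorem}\label{thm:generic}
Let $t,Q\ge1$ be integers. Suppose that we have explicit constructions of
\begin{itemize}
\item a $(Q,u,\kappa,K)$-tame $(\kappa,\Gamma)$-condenser $\Sel:\bit^n\times\bit^n\to\bit^s$, with $(Q+1)^t(t+2)s\le u$;
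\item strong seeded $(k_j,\eta)$-extractors $\Ext_j:\bit^n\times\bit^s\to\bit^{m_j}$ for $j=1,2$, with $m_1\le m_2$ and $k_j\ge\kappa+2s$;
\item a strong $t$-non-malleable $(k_1',k_2',\delta)$-extractor $\innerE$ on sources of length $n'=m_2+2s$, with output length $m$ and
\begin{equation}\label{eq:inner}
k_1'\le m_1-1-\log(1/\delta),\qquad k_2'\le m_2-2-(t+1)K-\log(1/\delta).
\end{equation}
\end{itemize}
Then there is an explicit strong $t$-non-malleable $(k_1,k_2,\eps)$-extractor on $n$-bit sources with output length $m$ and
\begin{equation}\label{eq:error}
\eps=(t+3)2^{-s}+2^{\Gamma+1}\big(2\eta+tn2^{-s}\big)+2^{(t+1)(s+\kappa)+2}\,\delta .
\end{equation}
\end{theorem}

\begin{proof}
View $\sigma\in\bit^s$ as an element of $\bF_{2^s}$, and let $h_\sigma(x)=\sum_{j=1}^nx_j\sigma^{j-1}$. Distinct strings have the same hash for at most $n$ values of $\sigma$. Define the $n'$-bit strings
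\[
\hat x(x,\sigma)=h_\sigma(x)\circ\Ext_1(x,\sigma)\circ0\cdots0,\qquad
\hat y(y,\sigma)=\sigma\circ h_\sigma(y)\circ\Ext_2(y,\sigma),
\]
and let $H_\sigma(x,y)=\innerE(\hat x(x,\sigma),\hat y(y,\sigma))$. Our extractor is
\[
\nmExt(x,y):=H_{\Sel(x,y)}(x,y).
\]
Fix sources $X,Y$ and tampering functions $(f_i,g_i)_{i\in[t]}$, and let $f_0,g_0$ be the identity. We prove the bound with $Y$ revealed. The proof with $X$ revealed is the same, with $x$ as the first argument of the test $\tau$ below.

Let $\tau(y,z_0,\dots,z_t)\in[0,1]$ be any test. For $\vec\sigma=(\sigma_0,\dots,\sigma_t)$ define
\begin{align*}
F_{\vec\sigma}(x,y)&=\prod_{i=0}^t\ind{\Sel(f_i(x),g_i(y))=\sigma_i},\\
W_{\vec\sigma}(x,y)&=\tau(y,z_0,z_1,\dots,z_t)-\bE\,\tau(y,U_m,z_1,\dots,z_t),\qquad\text{where } z_i=H_{\sigma_i}(f_i(x),g_i(y)).
\end{align*}
Then $|W_{\vec\sigma}|\le1$, and the advantage of the test is $\big|\sum_{\vec\sigma}\bE[F_{\vec\sigma}W_{\vec\sigma}]\big|$. We show that this is at most $\eps$.

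\paragraph{Discarding a small part of each source.}
Let $\cX_\sigma$ be the set of $x$ such that
\begin{itemize}
\item $\Pr[\Ext_1(X,\sigma)=\Ext_1(x,\sigma)]\le2^{1-m_1}$, and
\item $h_\sigma(f_i(x))\ne h_\sigma(x)$ for every $i\in[t]$ for which $f_i$ has no fixed point.
\end{itemize}
Define $\cY_\sigma$ in the same way from $Y$, $\Ext_2$, $m_2$ and the $g_i$.

\begin{claim}\label{clm:discard}
Each of $\Pr[X\notin\cX_{\Sel(X,Y)}]$ and $\Pr[Y\notin\cY_{\Sel(X,Y)}]$ is at most $2^{-s}+2^\Gamma(2\eta+tn2^{-s})$.
\end{claim}
\begin{proof}
Let $\pi_\sigma=\Pr[X\notin\cX_\sigma]$. In any distribution on $m_1$ bits, the points of probability above $2^{1-m_1}$ have total mass at most twice the distance from uniform. Hence the average of $\pi_\sigma$ over all $\sigma$ is at most $2\eta+tn2^{-s}$.

If $\pi_\sigma\ge2^{-2s}$, then $X$ conditioned on $X\notin\cX_\sigma$ is an $(n,\kappa)$-source independent of $Y$. The condenser property gives $\Pr[X\notin\cX_\sigma,\ \Sel(X,Y)=\sigma]\le\pi_\sigma2^{\Gamma-s}$. Otherwise this probability is at most $2^{-2s}$. Now sum over $\sigma$. The argument for $Y$ is identical.
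\end{proof}

\paragraph{No correlation with simple functions.}
Let $W^*_{\vec\sigma}$ equal $W_{\vec\sigma}$ on $\cX_{\sigma_0}\times\cY_{\sigma_0}$, and $0$ elsewhere. Put $K'=(t+1)K$.

\begin{claim}\label{clm:simple}
For every $\vec\sigma$ and every $K'$-simple function $G$, we have $|\bE[G\,W^*_{\vec\sigma}]|\le4\delta$.
\end{claim}
\begin{proof}
First consider a rectangle $\cA\times\cB\subseteq\cX_{\sigma_0}\times\cY_{\sigma_0}$ with $\Pr[X\in\cA]\ge\delta$ and $\Pr[Y\in\cB]\ge\delta2^{-K'-1}$. Condition on it. Then $\hat X=\hat x(X,\sigma_0)$ and $\hat Y=\hat y(Y,\sigma_0)$ are independent. By the definition of $\cX_{\sigma_0},\cY_{\sigma_0}$ and by~\eqref{eq:inner}, they have min-entropy at least $k_1'$ and $k_2'$.

We can sample $X$ from $\hat X$, and $Y$ from $\hat Y$, using fresh independent coins. Fix these coins. Then $Y$ is a function of $\hat Y$, and there are functions $\hat f_i,\hat g_i$ with
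\[
\hat x(f_i(X),\sigma_i)=\hat f_i(\hat X),\qquad \hat y(g_i(Y),\sigma_i)=\hat g_i(\hat Y).
\]
For each $i\in[t]$, one of them has no fixed point on the support of its argument. If $\sigma_i\ne\sigma_0$, this holds for $\hat g_i$, because $\hat y$ begins with the seed. If $\sigma_i=\sigma_0$, then one of $f_i,g_i$ has no fixed point, and the corresponding hash changes. Extend the functions outside the supports without fixed points. Since $\innerE$ is strong and $t$-non-malleable, averaging over the coins gives
\[
\big|\bE[W_{\vec\sigma}\mid\cA\times\cB]\big|\le\delta .
\]

Now let $G=\psi(y)\phi(x,\mu(y))$. The expectation in the claim is linear in each of $\psi$ and $\phi$, so we may assume that both take values $\pm1$. Partition $\cY_{\sigma_0}$ into at most $2^{K'+1}$ sets $\cB$ on which $\mu$ and $\psi$ are constant. For each $\cB$, split $\cX_{\sigma_0}$ into two sets $\cA$ according to the sign of $\phi$. Then $G$ is constant on each $\cA\times\cB$. The rectangles with $\Pr[Y\in\cB]<\delta2^{-K'-1}$ have total mass at most $\delta$. Those with $\Pr[X\in\cA]<\delta$ have total mass at most $2\delta$. The remaining ones contribute at most $\delta$ in total.
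\end{proof}

\paragraph{Approximating the seeds.}
\begin{claim}\label{clm:product}
For every $\vec\sigma$ there is a sum $P_{\vec\sigma}$ of at most $2^{(t+1)\kappa}$ functions that are $K'$-simple, such that $\bE|F_{\vec\sigma}-P_{\vec\sigma}|\le(t+1)2^{-(t+2)s}$.
\end{claim}
\begin{proof}
Let $\ell_i=(Q+1)^i(t+2)s\le u$, and let $F_i$ be the $i$-th factor of $F_{\vec\sigma}$. Apply tameness to $f_i(X)$, $\sigma_i$ and $\ell_i$, and substitute $(f_i(x),g_i(y))$ in the resulting function. This gives $P_i$ with $\bE|F_i-P_i|\le2^{-\ell_i}$ and $|P_i|\le2^{Q\ell_i}$. Take $P_{\vec\sigma}=\prod_iP_i$. Since $Q\sum_{j<i}\ell_j=\ell_i-\ell_0$, replacing the factors one at a time gives
\[
\bE|F_{\vec\sigma}-P_{\vec\sigma}|\le\sum_{i=0}^t\bE\Big[|F_i-P_i|\prod_{j<i}|P_j|\Big]\le(t+1)2^{-\ell_0}.\qedhere
\]
\end{proof}

To finish, replace $W_{\vec\sigma}$ by $W^*_{\vec\sigma}$ in $\sum_{\vec\sigma}\bE[F_{\vec\sigma}W_{\vec\sigma}]$. This changes the sum by at most twice the bound of Claim~\ref{clm:discard}. Next replace $F_{\vec\sigma}$ by $P_{\vec\sigma}$. There are $2^{(t+1)s}$ tuples $\vec\sigma$, so by Claim~\ref{clm:product} this changes the sum by at most $(t+1)2^{-s}$. By Claim~\ref{clm:simple}, what remains has absolute value at most $2^{(t+1)(s+\kappa)}\cdot4\delta$. These terms add up to~\eqref{eq:error}.
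\end{proof}

\section{A Tame Condenser}\label{sec:condenser}

\begin{theorem}\label{thm:condenser}
There is an integer $C_1$ such that the following holds for every $\gamma>0$ and all sufficiently large $n$. Let $2\le u\le B\le n$ be integers, and put
\[
L=\Big\lceil\frac{\log n}{\log B}\Big\rceil+1,\qquad Q=\lceil\log n\rceil^{C_1L},\qquad\kappa=u^{C_1}.
\]
If $Q\le u$ and $\kappa\le n$, then there is an explicit $(Q,u,\kappa,B\kappa)$-tame $(\kappa,\gamma s)$-condenser $\Sel:\bit^n\times\bit^n\to\bit^s$ with $\sqrt u\le s\le2\sqrt u$.
\end{theorem}

Throughout this section, the constants hidden in $O(\cdot)$ are absolute and do not depend on $C_1$. We choose $C_1$ large compared with them, and then take $n$ large.

\subsection{Digests}

We use the codes of Parvaresh and Vardy~\cite{PV05}. The proof below is the argument of Guruswami, Umans and Vadhan~\cite{GUV09}, specialized so that the list size does not grow.

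\begin{lemma}\label{lma:digest}
Let $\theta,e,B,N$ be positive integers with $\theta,B\ge2$ and $N\le2^e$. There is a map $\Dig:\bit^{B\theta e}\times[N]\to\bit^{\theta e}$, computable in time $\poly(B\theta e)$, with the following property. If $\cA\subseteq\bit^{\theta e}$ and $|\cA|<2^\theta$, then fewer than $2^\theta$ strings $z$ have $\Dig(z,i)\in\cA$ for more than $B\theta^2$ indices $i$.
\end{lemma}
\begin{proof}
Let $\bF=\bF_{2^e}$, fix distinct $a_1,\dots,a_N\in\bF$, and fix an irreducible polynomial $I$ of degree $B\theta$ over $\bF$. View $z$ as a polynomial over $\bF$ of degree less than $B\theta$. Put $z_j=z^{2^j}\bmod I$, and let
\[
\Dig(z,i)=\big(z_0(a_i),\dots,z_{\theta-1}(a_i)\big)\in\bF^\theta .
\]
There are $2^\theta>|\cA|$ multilinear monomials in $\theta$ variables, so some nonzero multilinear polynomial $R$ over $\bF$ vanishes on $\cA$. Suppose that $\Dig(z,i)\in\cA$ for more than $B\theta^2$ indices. The univariate polynomial $R(z_0,\dots,z_{\theta-1})$ has degree less than $B\theta^2$, so it is zero. Reducing modulo $I$, we see that $z$ is a root of $R(Z,Z^2,Z^4,\dots,Z^{2^{\theta-1}})$ in the extension field defined by $I$. This polynomial in $Z$ is nonzero and has degree less than $2^\theta$.
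\end{proof}

\subsection{The Construction}

\paragraph{Parameters.}
Let $\nu=\lceil\log n\rceil^2$ and $\eta_0=2^{-u^3}$. We choose the following objects in order.
\begin{enumerate}
\item $\snm:\bit^n\times\bit^d\to\bit$ is given by Lemma~\ref{lma:cgl} with $T=u^3$ and error $\eta_0^2$. Let $\kappa_0$ be its entropy requirement, and let $\theta=2d$. Then $\kappa_0,\theta\le u^{O(1)}$ and $d\ge u^3>\nu$.
\item $\Samp_1:\bit^{\theta^2}\times\bit^{d_1}\to\bit^{d-\nu}$ is a $(\theta,1/8)$-extractor from Lemma~\ref{lma:guv}, with $d_1=\Theta(\log\theta)$.
\item Let $b=\max\{B\theta^2,4^{d_1}\}$, $w=\lceil\log(bu)\rceil$ and $p=2^{-w}$. Let $M$ be the least integer with $(1-p)^M\le p$. Then
\begin{equation}\label{eq:params}
b\le Bu^{O(1)},\qquad bp\le 1/u,\qquad p(1-p)\le(1-p)^M\le p,\qquad 1/2\le Mp\le w .
\end{equation}
In particular $b\le M\le B^{O(1)}$ and $w=O(\log n)$.
\item $\Samp_2:\bit^{2\lceil\log M\rceil}\times\bit^{d_2}\to\bit^{d_1}$ is a $(2d_1,1/8)$-extractor from Lemma~\ref{lma:guv}, with $d_2=O(\log\log M)$. Thus $2^{d_2}\le u$. We regard $[M^2]$ as a subset of its inputs.
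\item Let $n_j=\theta^2B^{j-1}$ for $1\le j\le L$, so that $n_L\ge n$. For $j<L$, the map $\Dig_j:\bit^{n_{j+1}}\times[M^2]\to\bit^{n_j}$ is given by Lemma~\ref{lma:digest} with $e=\theta B^{j-1}$.
\item Let $w'=\lceil\log(M+1)\rceil$, $r=\lceil\sqrt u/w'\rceil$ and $s=rw'$. Then $\sqrt u\le s\le2\sqrt u$.
\end{enumerate}

\paragraph{The forest.}
Take $r$ complete $M$-ary trees of height $2L$, with the leaves at height $0$. The forest has $r\cdot B^{O(L)}=n^{O(1)}$ nodes. Since $2^\nu$ is superpolynomial, every quantity of size $n^{O(1)}$ below is less than $2^\nu$. We number the grandchildren of a node by $[M^2]$. On input $(x,y)$ we do the following.
\begin{enumerate}
\item Give each node of height $2j\ge2$ a \emph{digest} in $\bit^{n_j}$. Every root gets $y$, padded with zeros. If a node of height $2j+2\ge4$ has digest $z$, then its $i$-th grandchild gets $\Dig_j(z,i)$.
\item Let the leaf $v$ be the $i$-th grandchild of a node with digest $z$. Give it the strings
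\[
S_{v,a}=\Samp_1(z,\Samp_2(i,a)),\qquad a\in\bit^{d_2},
\]
and the $w$ \emph{leaf bits}
\[
\xi_{v,j}=\bigoplus_{a\in\bit^{d_2}}\snm\big(x,\ \langle v,j,a\rangle\circ S_{v,a}\big),\qquad j\in[w].
\]
Here $\langle v,j,a\rangle\in\bit^\nu$ is a name that is different for each triple.
\item Give each node a value $V_v\in\bit$. A leaf has value $1$ if and only if all its $w$ bits are $0$. An internal node has value $\prod_c(1-V_c)$, the NOR of its children $c$.
\item For each tree, write down in $w'$ bits the index of the first child of the root that has value $1$, or $0$ if there is none. The concatenation of these $r$ indices is $\Sel(x,y)$.
\end{enumerate}
This takes polynomial time. Note that the value of a node of height $2j\ge2$ is determined by $x$, its position, and its own digest.

\subsection{Bad Nodes}\label{sec:bad}

Fix an $(n,\kappa_0)$-source $X$. We define sets $\Bad_0,\dots,\Bad_L$ that depend only on the distribution of $X$.

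Call a seed $S\in\bit^d$ \emph{dependent} if the XOR of $\snm(X,S)$ with the values of $\snm(X,\cdot)$ at some set of at most $T$ other seeds has bias more than $2\eta_0$. At most an $\eta_0$ fraction of the seeds are dependent. To see this, let the functions $A_1,\dots,A_T$ in Lemma~\ref{lma:cgl} list such a set for each dependent seed, and choose their remaining values without fixed points. The statistical distance given a dependent seed is then more than $\eta_0$, while its average over all seeds is at most $\eta_0^2$.

Let $\Bad_0\subseteq\bit^{d-\nu}$ consist of the strings that form a dependent seed with some $\nu$-bit prefix. Its density is at most $2^\nu\eta_0\le1/8$. Let
\begin{align*}
\Bad_1&=\{z\in\bit^{n_1}:\ \Samp_1(z,a)\in\Bad_0\text{ for more than a quarter of all }a\in\bit^{d_1}\},\\
\Bad_{j+1}&=\{z\in\bit^{n_{j+1}}:\ \Dig_j(z,i)\in\Bad_j\text{ for more than $b$ indices }i\}\qquad(1\le j<L).
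\end{align*}
Given $y$, a leaf $v$ is \emph{bad} if all the strings $S_{v,a}$ lie in $\Bad_0$. A node of height $2j\ge2$ is \emph{bad} if its digest lies in $\Bad_j$. All other nodes, including those of odd height, are \emph{good}.

\begin{lemma}\label{lma:bad}
We have $|\Bad_j|<2^\theta$ for $1\le j\le L$. Moreover, for every $y$:
\begin{enumerate}
\item a good node of even positive height has at most $b$ bad grandchildren;
\item the XOR of any nonempty set of at most $u^2$ bits of good leaves has bias at most $2\eta_0$ over $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The size bound follows from~\eqref{eq:sampler} for $j=1$, and then inductively from Lemma~\ref{lma:digest}.

Item 1 holds by definition at heights $4$ and above. For a good node of height $2$ with digest $z$, the set $\{a:\Samp_1(z,a)\in\Bad_0\}$ has density at most $1/4$. By~\eqref{eq:sampler} applied to $\Samp_2$, fewer than $2^{2d_1}\le b$ indices $i$ have all their samples in this set.

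The XOR in item 2 involves at most $u^22^{d_2}\le T$ seeds of $\snm$. They are distinct because their names are distinct. At least one of them has a suffix outside $\Bad_0$, and so is not dependent.
\end{proof}

\subsection{Few Bad Nodes Affect the Output}\label{sec:relevant}

In this subsection we fix $y$ such that the roots are good. Delete every bad node together with its descendants, and call the remaining nodes \emph{live}. Let $\xi$ be the vector of all bits of live leaves. A live node with a bad child is \emph{spoiled}. Only nodes of odd height can be spoiled. By Lemma~\ref{lma:bad}, every live internal node has at least $M-b$ children that are live and unspoiled, and at most $b$ children that are spoiled.

For a live internal node $v$, let $\beta_v$ be the NOR of the values of its bad children, with $\beta_v=1$ if $v$ is unspoiled. From now on, $c$ ranges over the live children of $v$. Then
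\begin{equation}\label{eq:recursion}
V_v=\beta_v\prod_c(1-V_c).
\end{equation}
We make no assumption on how the $\beta_v$ depend on $\xi$. Instead, we bound $V_v$ between two functions of $\xi$ alone. For a live leaf put $V_v^+=V_v^-=V_v$, and for a live internal node put
\[
V_v^+=\prod_c(1-V_c^-),\qquad V_v^-=\ind{v\text{ is unspoiled}}\prod_c(1-V_c^+).
\]
By induction, $V_v^-\le V_v\le V_v^+$ for every assignment to the $\beta$'s of the spoiled nodes.

Define sets of spoiled nodes as follows. If $v$ is a leaf or $V_v^+=0$, let $\Rel_v=\emptyset$. Otherwise let $\Rel_v$ be the union of the sets $\Rel_c$, together with $v$ itself if it is spoiled. The set $\Rel$ of \emph{relevant} nodes is the union of $\Rel_v$ over the children $v$ of all the roots. It depends only on $\xi$. If $V_v^+=0$, then $V_v=0$ whatever the $\beta$'s are. Hence, by induction using~\eqref{eq:recursion}, $V_v$ is unchanged when we reset to $1$ all the $\beta$'s outside $\Rel_v$. It follows that the output of $\Sel$ is unchanged when we reset to $1$ all the $\beta$'s outside $\Rel$.

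\begin{lemma}\label{lma:ideal}
If $\xi$ is uniformly random, then $\Pr[V_v^+=1]\le2p$ for every live node $v$, and $\bE\,2^{|\Rel|}\le2^r$.
\end{lemma}
\begin{proof}
Write $p_v^\pm=\bE V_v^\pm$ and $q_v=\bE\,2^{|\Rel_v|}-1$. Let $\eps_h=(40w)^hbp$. Then $\eps_{2L}\le\nu^{2L}/u\le Q/u\le1$. We prove by induction on $h$ that every live node $v$ of height $h$ satisfies
\begin{enumerate}
\item $p_v^+\le(1+\eps_h)p$;
\item $p_v^-\ge(1-\eps_h)p$ and $q_v\le\eps_hp$, if $v$ is unspoiled;
\item $q_v\le4p$, if $v$ is spoiled.
\end{enumerate}
For a leaf, $p_v^\pm=p$ and $q_v=0$. Let $v$ have height $h+1$ and write $\eps=\eps_h$, so that $bp\le\eps$ and $40\eps w=\eps_{h+1}\le1$. The variables of different children depend on disjoint parts of $\xi$, so they are independent. By~\eqref{eq:params},
\[
p_v^+\le(1-p+\eps p)^{M-b}\le(1-p)^Me^{2bp+2\eps pM}\le pe^{4\eps w}\le(1+8\eps w)p .
\]
If $v$ is unspoiled, then
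\[
p_v^-\ge(1-p-\eps p)^M\ge(1-p)^M(1-2\eps p)^M\ge p(1-p)(1-2\eps w)\ge(1-3\eps w)p .
\]
It remains to bound $q_v$. By the induction hypothesis,
\begin{equation}\label{eq:sumq}
\sum_cq_c\le M\eps p+4bp\le5\eps w .
\end{equation}
Let $\lambda=2$ if $v$ is spoiled, and $\lambda=1$ otherwise. Then
\[
2^{|\Rel_v|}-1=\lambda\prod_c\Big[(1-V_c^-)\,2^{|\Rel_c|}\Big]-V_v^+ .
\]
The factor for $c$ has expectation at most $1-p_c^-+q_c$, which is at most $(1-p_c^-)e^{2q_c}$ because $p_c^-\le2p\le1/2$. Since $p_v^+=\prod_c(1-p_c^-)\le2p$, we get
\[
q_v\le p_v^+\big(\lambda e^{10\eps w}-1\big)\le2p\big(\lambda(1+20\eps w)-1\big).
\]
For $\lambda=1$ this is $\eps_{h+1}p$, and for $\lambda=2$ it is at most $4p$. This completes the induction.

Finally, \eqref{eq:sumq} applied at a root gives $\prod_c(1+q_c)\le e^{1/8}<2$. The $r$ trees are independent, so $\bE\,2^{|\Rel|}\le2^r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:condenser}}

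Until the last step, $X$ is an $(n,\kappa_0)$-source and the sets $\Bad_j$ are those of Section~\ref{sec:bad}. Let $\cY^*$ be the set of $y$ for which the roots are bad, so $|\cY^*|<2^\theta$. For $y\notin\cY^*$ we use the notation of Section~\ref{sec:relevant}. The symbol $\bE_X$ refers to the true distribution of $\xi$, and $\bE_U$ to the uniform distribution.

We will consider only Boolean functions of $\xi$ that are built from the following: the variables $V_v^\pm$, the indicators of $v\in\Rel$, and the recursion~\eqref{eq:recursion} with constants in place of the $\beta$'s. Each function that we use has a circuit of depth $O(L)$ and size $n^{O(1)}$. Call such functions \emph{shallow}. For example, $\ind{\Rel=J}$ is shallow for every set $J$. Indeed, a spoiled node is relevant exactly when $V^+=1$ at the node itself and at all its ancestors other than the root.

Fix an integer $\ell\in[s,u]$, and put $\zeta=2^{-7\ell\nu}$ and $D=\lfloor Q\ell/(2\nu)\rfloor\le u^2$.

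\begin{claim}\label{clm:fool}
Let $y\notin\cY^*$ and let $F(\xi)$ be shallow. Then $|\bE_XF-\bE_UF|\le2\zeta$. Moreover, there is a polynomial $P_F$ of degree at most $D$, with coefficients in $[-2,2]$, such that $\bE_X|F-P_F|\le3\zeta$.
\end{claim}
\begin{proof}
Take $P^\pm$ from Lemma~\ref{lma:sandwich}. Their degree is at most $\nu^{O(L)}\cdot7\ell\nu\le D$, by the choice of $C_1$. Each has at most $2^{\nu D}\le2^{u^2}$ monomials. By Lemma~\ref{lma:bad},
\[
|\bE_XP^\pm-\bE_UP^\pm|\le2^{u^2}\cdot2\cdot2\eta_0\le\zeta/2 .
\]
Both statements now follow from $P^-\le F\le P^+$, with $P_F=P^-$.
\end{proof}

\paragraph{$\Sel$ is a condenser.}
Let $X,Y$ be independent $(n,\kappa)$-sources, and fix an output $\sigma$. In each tree, $\sigma$ specifies a node that must have value $1$. This is a child of the root if the index is positive, and the root itself if the index is $0$. For $y\notin\cY^*$ these $r$ nodes are live, and $\Sel(x,y)=\sigma$ implies that $V^+=1$ at all of them. The latter event is shallow. By Lemma~\ref{lma:ideal}, its probability under the uniform distribution is at most $(2p)^r$.

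By~\eqref{eq:params} we have $w-1\le w'\le w+\log w+2$. Using Claim~\ref{clm:fool} with $\ell=s$, and $\kappa\ge\theta+s$, we obtain
\[
\Pr[\Sel(X,Y)=\sigma]\le(2p)^r+2\zeta+2^{\theta-\kappa}\le3\cdot2^{-r(w-1)} .
\]
So the entropy gap is at most $r(\log w+3)+2\le s(\log w+5)/(w-1)$. Since $w\ge\log u$ tends to infinity with $n$, this is at most $\gamma s$.

\paragraph{Approximating the indicator.}
Fix $\sigma$ and $y\notin\cY^*$. For a set $J$ of spoiled nodes and $a\in\bit^J$, let $F_{J,a}(\xi)$ be the indicator of the following event: $\Rel=J$, and the output is $\sigma$ when the $\beta$'s are set to $a$ on $J$ and to $1$ elsewhere. This function is shallow. By Section~\ref{sec:relevant}, for every $x$,
\[
\ind{\Sel(x,y)=\sigma}=\sum_{J,a}F_{J,a}(\xi)\cdot\ind{\beta_J=a},
\]
where $\beta_J=(\beta_v)_{v\in J}$, and $\xi$ and $\beta_J$ take their true values on $(x,y)$. Define
\begin{equation}\label{eq:P0}
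P_0(x,y)=\sum_{|J|\le4\ell}\ \sum_{a\in\bit^J}P_{F_{J,a}}(\xi)\cdot\ind{\beta_J=a}.
\end{equation}
This sum has at most $2^{4\ell\nu}$ terms. The omitted terms add up to at most $\ind{|\Rel|>4\ell}$. By Lemma~\ref{lma:ideal} and Markov's inequality, $\Pr_U[|\Rel|>4\ell]\le2^{r-4\ell}\le2^{-3\ell}$. Applying Claim~\ref{clm:fool} to $\ind{\Rel=J}$ for each $J$ with $|J|\le4\ell$ gives
\[
\Pr_X[|\Rel|>4\ell]\le2^{-3\ell}+2^{4\ell\nu}\cdot2\zeta .
\]
The factors $\ind{\beta_J=a}$ are bounded by $1$, so
\[
\bE_X\big|\ind{\Sel(X,y)=\sigma}-P_0(X,y)\big|\le2^{-3\ell}+2^{4\ell\nu}\cdot5\zeta\le2^{-\ell}.
\]
For $y\in\cY^*$ we define $P_0(x,y)=\ind{\Sel(x,y)=\sigma}$, with no error.

\paragraph{The approximation is a short sum of simple functions.}
The part of $P_0$ supported on $y\in\cY^*$ is $\theta$-simple: the message is the index of $y$ in $\cY^*$. Expand the other part~\eqref{eq:P0} into monomials. We get a sum of functions
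\[
\psi_{J,a,S}(y)\cdot\chi_S(\xi)\cdot\ind{\beta_J=a},\qquad|\psi_{J,a,S}|\le2 .
\]
Here $J$ ranges over the sets of at most $4\ell$ nodes of the whole forest, and $S$ over the sets of at most $D$ leaf bits of the whole forest, so the index set does not depend on $y$. The coefficient $\psi_{J,a,S}(y)$ is taken to be $0$ unless $y\notin\cY^*$, all nodes of $J$ are spoiled, and all bits of $S$ belong to live leaves.

When the coefficient is nonzero, $\chi_S(\xi)\cdot\ind{\beta_J=a}$ is determined by $x$ and the following message $\mu(y)$.
\begin{itemize}
\item For each bit in $S$, and each node of height $1$ in $J$, send the digest of its ancestor of height $2$. This costs $\theta^2$ bits each. The digest determines the strings of all leaves below that ancestor, and which of these leaves are bad.
\item For each node of height $2j+1\ge3$ in $J$, list its bad children. Give the position of each, and the index of its digest in $\Bad_j$. The parent of this node is good, so there are at most $b$ such children, and the list costs at most $b(\nu+\theta)$ bits. Together with $x$, it determines the values of the bad children, and hence the $\beta$ of the node.
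\end{itemize}
The length of the message is at most $(D+4\ell)\theta^2+4\ell b(\nu+\theta)\le Bu^{O(1)}\le B\kappa$. So each term is twice a $B\kappa$-simple function. Altogether, $P_0$ is a sum of at most
\[
1+2\cdot2^{4\ell\nu}\cdot2^{\nu D}\le2^{Q\ell}
\]
functions that are $B\kappa$-simple. In particular $|P_0|\le2^{Q\ell}$.

\paragraph{Arbitrary distributions.}
Now let $X$ be any random variable on $\bit^n$, and let $\cA=\{x:\Pr[X=x]>2^{-\kappa_0-u}\}$. The function
\[
P_1(x,y)=\ind{x\in\cA}\cdot\ind{\Sel(x,y)=\sigma}=\sum_{x_0\in\cA}\ind{x=x_0}\cdot\ind{\Sel(x_0,y)=\sigma}
\]
is a sum of at most $2^{\kappa_0+u}$ functions that are $0$-simple. If $\Pr[X\notin\cA]\le2^{-\ell}$, take $P=P_1$. Otherwise $X$ conditioned on $X\notin\cA$ is an $(n,\kappa_0)$-source. Let $P_0$ be the approximation for that source, and take $P=P_1+\ind{x\notin\cA}\cdot P_0$.

In both cases the error is at most $2^{-\ell}$ for every $y$, and $|P|\le2^{Q\ell}$. The number of simple terms is at most $2^{\kappa_0+u}+2^{u^2}\le2^\kappa$. Thus $\Sel$ is $(Q,u,\kappa,B\kappa)$-tame. \qed

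\section{A Two-Source Non-malleable Extractor}\label{sec:final}

\begin{theorem}[Main theorem]\label{thm:main}
There are constants $C,c>0$ such that the following holds for all sufficiently large $n$. If $1\le k_1\le k_2\le n$ and
\begin{equation}\label{eq:main}
\log k_1\cdot\log k_2\ge C\log n\log\log n,
\end{equation}
then there is an explicit strong non-malleable $(k_1,k_2,2^{-k_1^c})$-extractor $\nmExt:\bit^n\times\bit^n\to\bit^m$ with $m\ge ck_1$.

When $k_1=k_2$, the extractor can be made $t$-non-malleable for any constant $t$, with $C$ and $c$ depending on $t$.
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem~\ref{thm:generic}, treating $t$ as a constant. Note that~\eqref{eq:main} implies $k_1\ge(\log n)^C$.

\paragraph{The condenser.}
Let $\gamma=1/(4C_{1/2})$, where $C_{1/2}$ is the constant of Lemma~\ref{lma:guv} for $\alpha=1/2$. Apply Theorem~\ref{thm:condenser} with this $\gamma$ and
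\[
u=\big\lfloor k_1^{1/(4C_1)}\big\rfloor,\qquad B=\big\lfloor\sqrt{k_2}\big\rfloor .
\]
Then $u\le B$, $\kappa\le k_1^{1/4}$, and $K=B\kappa\le k_2^{3/4}$. Also $L\le5\log n/\log k_2$, so by~\eqref{eq:main},
\[
\log Q\le\frac{10C_1\log n\log\log n}{\log k_2}\le\frac{10C_1}{C}\log k_1 .
\]
Choose $C$ so large that this gives $Q\le u^{1/(4t+4)}$. Then Theorem~\ref{thm:condenser} applies, and $(Q+1)^t(t+2)s\le u$ because $s\le2\sqrt u$. Moreover $s\ge\sqrt u\ge\log^2n$, and the entropy gap is $\Gamma=\gamma s$.

\paragraph{The seeded extractors.}
Let $m_j=\lfloor k_j/2\rfloor$ and $\eta=2^{-2\gamma s}$. We have $C_{1/2}\log(n/\eta)\le s$ and $\log(1/\eta)\le\sqrt{k_1}$, so Lemma~\ref{lma:guv} provides $\Ext_1$ and $\Ext_2$. Clearly $k_j\ge\kappa+2s$.

\paragraph{The inner extractor.}
Let $n'=m_2+2s=(1+o(1))m_2$. For $t=1$, put $k=\lfloor m_1/2\rfloor$. Take the extractor of Lemma~\ref{lma:li23} for length $n'$ and entropy $k$, and truncate its output to $m=\lfloor c_0k/8\rfloor$ bits. By Lemma~\ref{lma:strong}, it is a strong non-malleable extractor with
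\[
k_1'=(1+c_0)k,\qquad k_2'=3n'/4+c_0k,\qquad\delta=2^{-c_0k/2}.
\]
For general $t$ and $k_1=k_2$, take instead the extractor of Lemma~\ref{lma:li26}, with $k_1'=k_2'=n'/2$ and $\delta=2^{-c_tn'}$. Since $c_0,c_t\le1/100$ and $K=o(k_2)$, condition~\eqref{eq:inner} holds in both cases. In both cases $m=\Omega(k_1)$ and $\delta=2^{-\Omega(k_1)}$.

\paragraph{The error.}
The first two terms of~\eqref{eq:error} are $2^{-\Omega(s)}$, because $\Gamma=\gamma s$, $\eta=2^{-2\gamma s}$, $\gamma\le1/4$ and $\log n=o(s)$. The third is $2^{-\Omega(k_1)}$, because $s+\kappa=o(k_1)$. As $s\ge\sqrt u=k_1^{\Omega(1)}$, the total is at most $2^{-k_1^c}$ for a suitable $c>0$.
\end{proof}

\begin{remark}
We may assume that $c\le1/4$ and, by increasing $C$, that $Cc\ge2$. The error is then at most $2^{-\log^2n}$ throughout the range~\eqref{eq:main}, so it is always negligible.
\end{remark}

\begin{corollary}\label{cor:cases}
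There are explicit strong two-source non-malleable extractors with output length $\Omega(k_1)$ and negligible error $2^{-k_1^{\Omega(1)}}$ in each of the following cases:
\begin{enumerate}
\item $k_1=(\log n)^{C/\delta}$ and $k_2=n^\delta$, for any constant $0<\delta\le1$;
\item $k_1=k_2\ge2^{C\sqrt{\log n\log\log n}}$.
\end{enumerate}
Here $C$ is an absolute constant.
\end{corollary}
\begin{proof}
Both choices satisfy~\eqref{eq:main}.
\end{proof}

\section{A Two-Source Non-malleable Extractor with Longer Output}\label{sec:long}

As in~\cite{AKOOS22,ACO23}, the output can serve as a seed for extracting from the source with more entropy. We do not claim that the resulting extractor is strong.

\begin{corollary}\label{cor:long}
Let $\alpha\in(0,1)$ be a constant. Under the hypotheses of Theorem~\ref{thm:main}, and for sufficiently large $n$, there is an explicit non-malleable $(k_1,k_2,3\cdot2^{-k_1^c})$-extractor with output length $m^*=\lfloor(1-\alpha)k_2/2\rfloor$.
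\end{corollary}
\begin{proof}
Let $\eps=2^{-k_1^c}$. By Lemma~\ref{lma:guv} there is an explicit strong seeded $(k_2/2,\eps)$-extractor $\Ext$ with output length $m^*$, whose seed has the same length as the output of $\nmExt$. We output $\Ext(y,\nmExt(x,y))$.

Let $Z=\nmExt(X,Y)$ and $Z'=\nmExt(f(X),g(Y))$. By strongness, at a cost of $\eps$ we may replace $Z$ by a uniform string that is independent of $(Y,Z')$. The tampered output $\Ext(g(Y),Z')$ is an $m^*$-bit function of $(Y,Z')$. Except with probability $\eps$, conditioning on its value leaves $Y$ with min-entropy at least $k_2-m^*-\log(1/\eps)\ge k_2/2$. The seed remains uniform and independent of $Y$, so the output is then $\eps$-close to uniform.
\end{proof}

\end{document}
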